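\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CN}{\mathbb{C}^N}
\newcommand{\N}{\mathbb{N}}
\def\dbl{[\hskip -1pt [}
\def\dbr{]\hskip -1pt]}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\begin{document}

\title{A short proof of finite jet determination for CR mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lamel and Mir showed that if a smooth generic submanifold $M\subset\CN$ is
essentially finite and of finite type, then the Taylor series at $p\in M$ of a
finite CR mapping into a generic submanifold of $\CN$ of the same dimension is
determined by a jet whose order depends only on $(M,p)$ and is
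upper-semicontinuous in $p$. We give a short, self-contained proof. It bounds
the order of vanishing of the difference of two mappings directly, by means of
one linearized reflection identity and one iterated commutator of flows. The
argument gives a closed formula for the jet order, and applies without change
when $M$ is of finite type and merely holomorphically nondegenerate.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

A mapping that preserves a nondegenerate geometric structure can often be
recognized from finitely many of its derivatives at one point. The model in CR
geometry is the determination by $2$-jets of biholomorphisms between
Levi-nondegenerate real-analytic hypersurfaces, which comes from the work of
E.~Cartan \cite{Ca}, Tanaka \cite{Ta} and Chern--Moser \cite{CM}. The survey
\cite{LMsurvey} describes the theory that has grown out of it. Our subject is
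the following theorem of Lamel and Mir \cite{LM}, in which the manifolds may be
Levi-degenerate and of any codimension, and the mappings need not be invertible.
The terminology is recalled in \S\ref{s:formal}; smooth means
$\mathcal C^\infty$.

\begin{thm}\label{t:main1}
Let $M\subset\CN$ be a smooth generic submanifold, everywhere essentially finite
and everywhere of finite type. There is an upper-semicontinuous function
$M\ni p\mapsto\ell_p\in\N$ with the following property. If $M'\subset\CN$ is a
smooth generic submanifold with $\dim M'=\dim M$, and
$h_1,h_2\colon(M,p)\to M'$ are germs of smooth finite CR mappings with
$j_p^{\ell_p}h_1=j_p^{\ell_p}h_2$, then $j_p^kh_1=j_p^kh_2$ for all $k$.
\end{thm}

Earlier theorems of Baouendi, Ebenfelt and Rothschild \cite{BER5} and of
Baouendi, Mir and Rothschild \cite{BMR} gave a jet order that depends on one of
the two mappings, with no control in $p$. Later, Juhlin \cite{J} obtained finite
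jet determination under holomorphic nondegeneracy, even for real-analytic
hypersurfaces at points of infinite type, which our argument does not reach.
Locally bounded jet orders are known for mappings of real-analytic minimal
manifolds into spheres and into suitable Nash targets of any dimension
\cite{MZ,LMNash,LMR}. For Theorem~\ref{t:main1} itself, with its smooth
manifolds, arbitrary targets and semicontinuity, the closest work we know
remains \cite{LM}.

The proof in \cite{LM} determines the mapping on the first Segre set, then its
transversal derivatives there, and then its derivatives on all higher Segre
sets. It relies on the prolonged reflection identities of \cite{LM2}, on the
Segre set criterion for finite type \cite{BER4}, and on a transversality theorem
of Ebenfelt and Rothschild \cite{ER}. The proof below has none of these three
stages and quotes none of these results. Beyond the definitions, it uses only
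basic properties of power series rings.

The idea is as follows. Suppose that the difference $D$ of the two mappings
vanishes to a large finite order $m$. We move the variable point of the
complexification of $M$ along flows of $(1,0)$ and $(0,1)$ vector fields, and
measure orders of vanishing with a small weight on the time variable. The
reflection identity keeps the weighted orders of $D$ and $\bar D$ within a
constant of each other. Every flow fixes either $D$ or $\bar D$, so each flow
costs at most a constant. But by finite type, a bounded number of flows lowers
the weighted order of $D$ by a fixed fraction of $m$. Hence $m$ is bounded.

This proves somewhat more than Theorem~\ref{t:main1}. Let $\mu(p)$ be the length
of the brackets needed to span $\C T_pM$, and let $\lambda(p)$ be the measure of
degeneracy of $M$ at $p$ given by Definition~\ref{d:lambda}.

\begin{thm}\label{t:main2}
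Let $M\subset\CN$ be a smooth generic submanifold whose associated formal
submanifold at every point is of finite type and holomorphically nondegenerate.
Then
\[
\ell_p:=3N\,2^{\mu(p)}\lambda(p)
\]
is finite and upper-semicontinuous on $M$. Let $h_1,h_2\colon(M,p)\to M'$ be
germs of smooth CR mappings into a smooth generic submanifold $M'\subset\CN$
with $\dim M'=\dim M$. Assume that $h_1$ is CR-transversal, or that its formal
Jacobian determinant is not the zero series. If
$j_p^{\ell_p}h_1=j_p^{\ell_p}h_2$, then $j_p^kh_1=j_p^kh_2$ for all $k$.
\end{thm}

We have not optimized the factor $3N2^{\mu}$, and the jet order of \cite{LM} is
often smaller when it applies. Linear growth in $\lambda$, however, cannot be
avoided. This is seen from a variant of an example in \cite[\S1]{LM}, itself
adapted from \cite{ELZ}.

\begin{exa}
For $q\geq2$, the hypersurface $\imag w=|z_1|^2+\real(z_2\bar z_3^{\,q})$ in
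$\C^4$ has $\mu(0)=2$ and $\lambda(0)\leq2q-1$; for $k=1$,
Definition~\ref{d:lambda} produces a nonzero multiple of $(z_3\chi_3)^{q-1}$.
The automorphism $(z_1,z_2+iz_3^q,z_3,w)$ preserves the hypersurface and has the
same $(q-1)$-jet at $0$ as the identity.
\end{exa}

Several ingredients are borrowed. Differentiating the mapping equation along CR
vector fields is the classical reflection method, see \cite{BERbook}. That
transversality bounds the degeneracy of the resulting system in terms of $M$
alone is a central observation of \cite{LM}, and $\lambda$ is modelled on the
invariants $\kappa_M$ and $\nu_M(k)$ defined there. Compositions of flows are
Merker's form \cite{Me} of the Segre sets of Baouendi, Ebenfelt and Rothschild.
Realizing brackets by commutators of flows is familiar from the theorems of Chow
\cite{Ch} and H\"ormander \cite{Ho}. Weighted orders are akin to blow-ups, which
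were applied to jet determination, in a different way, in \cite{LM6}.
Lemma~\ref{l:trans} is due to Ebenfelt and Son \cite{ES}. What we believe to be
new is the comparison of weighted orders in \S\ref{s:proof}, and the formula to
which it leads.

Section~\ref{s:formal} sets up the formal language and the two invariants. The
formal version of the result, Theorem~\ref{t:main}, is stated in
\S\ref{s:statement} and proved in \S\ref{s:proof}. We return to smooth
submanifolds in \S\ref{s:end}.

\section{Formal submanifolds, mappings and invariants}\label{s:formal}

\subsection{Power series}\label{ss:basic}

The order $\ord f$ of a formal power series is the least degree of a monomial
occurring in it, with $\ord0=\infty$. The order of a vector is the least order
of its components. The \emph{generic rank} of a formal map
$F\colon(\C^r_y,0)\to(\C^{r'},0)$ is the rank of its Jacobian matrix over the
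fraction field of $\C\dbl y\dbr$. The map is \emph{finite} if its components
generate an ideal of finite codimension.

A finite map has generic rank $r$. Indeed, $\C\dbl y\dbr$ is then a finite
module over the subring of power series in $F$. The extension of fraction fields
is thus algebraic, of characteristic zero, so a derivation of $\C\dbl y\dbr$
that annihilates $F$ is zero.

\subsection{Formal generic submanifolds and their vector fields}\label{ss:manifolds}

For $f\in\C\dbl Z,\zeta\dbr$, where $Z,\zeta\in\CN$, let $\bar f$ be obtained by
conjugating the coefficients \emph{and} exchanging $Z$ with $\zeta$. A
\emph{formal generic submanifold} $M\subset\CN$ of codimension $d$ is given by a
column $\rho\in\C\dbl Z,\zeta\dbr^d$ such that $\bar\rho=\rho$, $\rho(0)=0$, and
the $d\times N$ matrix $\rho_Z(0)$ has rank $d$. We put $n=N-d$ and work in the
ring
\[
R:=\C\dbl Z,\zeta\dbr/(\rho).
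\]
The matrices $\rho_Z$ and $\rho_\zeta$ are computed in $\C\dbl Z,\zeta\dbr$ and
then reduced modulo $(\rho)$. After permuting the coordinates, we write
$Z=(z,w)$ and $\zeta=(\chi,\tau)$ in $\C^n\times\C^d$, with $\rho_w(0)$ and
$\rho_\tau(0)$ invertible. Solving $\rho=0$ for $\tau$ gives
\[
R=\C\dbl x\dbr,\qquad x=(Z,\chi).
\]
Orders in $R$ are taken with respect to $x$, that is, to the maximal ideal. Both
the inclusion $\C\dbl Z\dbr\subset R$ and the involution $f\mapsto\bar f$ of $R$
preserve them.

A \emph{vector field} is a $\C$-linear derivation of $R$. It is of type $(0,1)$
if it annihilates $Z$, of type $(1,0)$ if it annihilates $\zeta$, and we call it
\emph{pure} in either case. In the coordinates $x$, the $R$-modules of $(0,1)$
and $(1,0)$ fields have the respective bases
\begin{equation}\label{e:basis}
L_j=\frac{\partial}{\partial\chi_j},\qquad
\bar L_j=\frac{\partial}{\partial z_j}
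-(\rho_w^{-1}\rho_{z_j})\cdot\frac{\partial}{\partial w},\qquad 1\leq j\leq n.
\end{equation}

A family $(M_s)$, indexed by a topological space, is \emph{continuous} if it is
given by series $\rho(Z,\zeta;s)$ whose coefficients are continuous in $s$.
Expanding a local defining function of a smooth generic submanifold at a
variable point $p$ of the submanifold gives such a family. Conditions and
invariants at $p$ always refer to this associated formal submanifold.

\subsection{Formal mappings}\label{ss:maps}

Let $M'\subset\CN$ be a second formal generic submanifold of codimension $d$,
given by $\rho'(Z',\zeta')$. A formal map $H=H(Z)\colon(\CN,0)\to(\CN,0)$
\emph{sends $M$ into $M'$} if $\rho'(H,\bar H)=a\rho$ for some $d\times d$
matrix $a$ over $\C\dbl Z,\zeta\dbr$. Differentiation then gives, in $R$,
\begin{equation}\label{e:chain}
\rho'_{Z'}(H,\bar H)\,H_Z=a\,\rho_Z,\qquad
\rho'_{\zeta'}(H,\bar H)\,\bar H_\zeta=a\,\rho_\zeta.
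\end{equation}
The map is \emph{CR-transversal} if the image of $H_Z(0)$ and
$T^{1,0}_0M'=\ker\rho'_{Z'}(0)$ together span $\CN$. This means that
$\rho'_{Z'}(0)H_Z(0)$ has rank $d$, or, by \eqref{e:chain}, that $a$ is
invertible.

Suppose that $h\colon(M,p)\to(M',p')$ is a germ of a smooth CR mapping between
smooth generic submanifolds, and translate $p$ and $p'$ to $0$. Then $R$ is the
ring of Taylor series at $p$ of smooth functions on $M$. The Taylor series $H$
of $h$ is annihilated by the $L_j$, so it lies in $\C\dbl Z\dbr^N$, and it sends
$M$ into $M'$ formally (see \cite[\S1.7]{BERbook}). One calls $h$ finite, or
CR-transversal, when $H$ is. The formal Jacobian determinant of $h$ is
$\det H_Z$.

\subsection{Nondegeneracy conditions and the invariant $\lambda$}\label{ss:nondeg}

\begin{defn}\label{d:lambda}
For $k\geq1$, consider all determinants $\Delta\in R$ formed with $N$ rows taken
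from the matrices $L^\alpha\rho_Z$, $|\alpha|\leq k$. Let $\delta_M(k)$ be the
least of their orders, and set
\[
\lambda_M:=\min_{k\geq1}\,\bigl(k+\delta_M(k)\bigr)\in\N\cup\{\infty\}.
\]
\end{defn}

These numbers depend neither on the coordinates nor on the generators, real or
not, of the ideal $(\rho)$. Indeed, $\delta_M(k)$ is the least order of a
determinant of $N$ elements of the module $E_k\subset R^N$ generated by the rows
of all $X_1\cdots X_j\rho_Z$, with $0\leq j\leq k$ and $X_i$ of type $(0,1)$. A
change of generators multiplies $\rho_Z$ on the left by an invertible matrix
over $R$, which leaves $E_k$ unchanged by the Leibniz rule. A change of the
coordinates $Z$ multiplies $\rho_Z$, and hence $E_k$, on the right by an
invertible matrix over $\C\dbl Z\dbr$.

The usual nondegeneracy conditions are stated in normal coordinates
\cite{BERbook,LM}. In these, $(\rho)$ is generated by the components of
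\begin{equation}\label{e:normal}
\tau-\sum_{\alpha\in\N^n}q_\alpha(z,w)\chi^\alpha,\qquad
q_0=w,\quad q_\alpha(0,w)=0\ \text{ for }\alpha\neq0.
\end{equation}
One says that $M$ is
\begin{enumerate}
\item[(a)] \emph{essentially finite} if
$z\mapsto(q_\alpha(z,0))_{|\alpha|\leq k}$ is finite for some $k$;
\item[(b)] \emph{in the class $\mathcal C$} of \cite{LM} if this map has generic
rank $n$ for some $k$;
\item[(c)] \emph{holomorphically nondegenerate} if
$Z\mapsto(q_\alpha(Z))_{|\alpha|\leq k}$ has generic rank $N$ for some $k$.
\end{enumerate}
We have
\begin{equation}\label{e:implications}
\text{(a)}\ \Longrightarrow\ \text{(b)}\ \Longrightarrow\ \text{(c)}\
\Longrightarrow\ \lambda_M<\infty.
\end{equation}
The first implication follows from \S\ref{ss:basic} and the second from $q_0=w$.
For the third, use the generators \eqref{e:normal}: at $\chi=0$, the matrix
$L^\alpha\rho_Z$ equals $-\alpha!\,\partial q_\alpha/\partial Z$.

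\subsection{Finite type and the invariant $\mu$}\label{ss:type}

A \emph{bracket of length $1$} is a pure vector field. A \emph{bracket of length
$\ell+1$} is a field $[X,Y]$ with $X$ pure and $Y$ a bracket of length $\ell$.
By the Jacobi identity, the brackets span the Lie algebra generated by the pure
fields. The submanifold $M$ is \emph{of finite type} if their values at $x=0$
span $\C^{2N-d}$. We then denote by $\mu_M$ the least $\mu$ such that the
brackets of length at most $\mu$ suffice.

\section{Statement of the result for formal submanifolds}\label{s:statement}

By \eqref{e:implications}, the following theorem contains the formal
determination theorem of \cite[\S3]{LM}, where $M$ is in the class $\mathcal C$
and both maps are CR-transversal.

\begin{thm}\label{t:main}
Let $M\subset\CN$ be a formal generic submanifold of finite type with
$\lambda_M<\infty$, and set $K_M:=3N\,2^{\mu_M}\lambda_M$.
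\begin{enumerate}
\item[{\rm(i)}] Let $H_1,H_2$ be formal maps sending $M$ into a formal generic
submanifold $M'\subset\CN$ of the same dimension, with $H_1$ CR-transversal. If
$\ord(H_2-H_1)>K_M$, then $H_1=H_2$.
\item[{\rm(ii)}] If $(M_s)$ is a continuous family with $M_{s_0}=M$, then for
$s$ near $s_0$ the submanifold $M_s$ is of finite type, $\lambda_{M_s}<\infty$,
and $K_{M_s}\leq K_M$.
\end{enumerate}
\end{thm}

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

Write $\mu=\mu_M$ and $\lambda=\lambda_M$. Fix $k$ and a determinant $\Delta$ as
in Definition~\ref{d:lambda} such that
\[
k+\ord\Delta=\lambda.
\]
Let $H_1,H_2$ send $M$ into $M'$, with $H_1$ CR-transversal. Put $D=H_2-H_1$,
and let $I$ and $\bar I$ be the ideals of $R$ generated by the components of $D$
and of $\bar D$ respectively. For an ideal $A\subset R$, let $A^{(k)}$ be the
ideal generated by all $X_1\cdots X_jf$, where $f\in A$, $0\leq j\leq k$, and
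the $X_i$ are vector fields.

\subsection{The linearized reflection identity}

The target enters the proof only through the next lemma.

\begin{lem}\label{l:reflection}
We have $\Delta\, I\subset I^2+\bar I^{(k)}$ and
$\bar\Delta\,\bar I\subset\bar I^2+I^{(k)}$.
\end{lem}

\begin{proof}
Let $a$ be the invertible matrix attached to $H_1$ in \S\ref{ss:maps}, and put
$P=a^{-1}\rho'_{Z'}(H_1,\bar H_1)$. Then
\[
P\,(H_1)_Z=\rho_Z,\qquad PD\equiv0 \pmod{I^2+\bar I}.
\]
The first relation is \eqref{e:chain}. The second is Taylor's formula applied to
the identity $\rho'(H_1+D,\bar H_1+\bar D)-\rho'(H_1,\bar H_1)=0$ in $R$. The
fields $L_j$ annihilate $(H_1)_Z$ and $D$, and in particular they preserve
$I^2$. Hence, for $|\alpha|\leq k$,
\[
(L^\alpha P)\,(H_1)_Z=L^\alpha\rho_Z,\qquad
(L^\alpha P)\,D\equiv0\pmod{I^2+\bar I^{(k)}}.
\]
Let $B$ be the $N\times N$ matrix made of those rows of the $L^\alpha P$ that
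correspond to the rows of $\Delta$. Then $\det B\cdot\det(H_1)_Z=\Delta$ and
$BD\equiv0$. Cramer's rule gives $(\det B)D\equiv0$, and so $\Delta D\equiv0$.
This is the first inclusion, and the second is its conjugate.
\end{proof}

\subsection{Weighted orders along flows}

Let $t$ be one new variable, and let vector fields act on
$R\dbl t\dbr=\C\dbl x,t\dbr$ coefficientwise in $t$. By a \emph{flow} we mean an
operator
\[
e^{tX}=\sum_{j\geq0}\frac{t^jX^j}{j!},\qquad X\text{ pure}.
\]
It is a $\C\dbl t\dbr$-algebra automorphism of $R\dbl t\dbr$, and its inverse is
the flow of $-X$. The finite products of flows therefore form a group $G$. Each
$g\in G$ is the identity modulo $t$ and acts by substitution: $gf=f(gx)$ for
$f\in R$.

Give each $x_i$ the weight $1$, and give $t$ the weight $1/(2\mu)$. For $g\in G$
and $f\in R$, define
\[
\nu_g(f):=\text{the least weight of a monomial occurring in }gf,\qquad
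\nu_g(0):=\infty.
\]
This is a nonnegative valuation on $R$: we have
$\nu_g(f_1f_2)=\nu_g(f_1)+\nu_g(f_2)$ and
$\nu_g(f_1+f_2)\geq\min\{\nu_g(f_1),\nu_g(f_2)\}$. For an ideal $A$ we put
$\nu_g(A)=\min_{f\in A}\nu_g(f)$. The minimum is attained on any set of
generators.

\begin{lem}\label{l:order}
For all $g\in G$, $f\in R$ and all vector fields $X$,
\[
\frac{\ord f}{2\mu}\leq\nu_g(f)\leq\ord f,\qquad \nu_g(Xf)\geq\nu_g(f)-1.
\]
\end{lem}

\begin{proof}
Every monomial of $f(gx)$ has degree at least $\ord f$ in $(x,t)$, which gives
the lower bound. The upper bound holds because $gf|_{t=0}=f$. Finally,
$g(Xf)=(gXg^{-1})(gf)$, and $gXg^{-1}$ is a derivation of $\C\dbl x,t\dbr$ that
annihilates $t$. It is thus of the form $\sum b_i(x,t)\,\partial/\partial x_i$,
and lowers weights by at most $1$.
\end{proof}

Finite type is used in the following form.

\begin{lem}\label{l:drop}
For every nonzero $f\in\C\dbl Z\dbr$ there is a product $g$ of at most
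$3\cdot2^{\mu-1}$ flows such that
\[
\nu_g(f)\leq\Bigl(1-\frac1{2N}\Bigr)\ord f.
\]
\end{lem}

\begin{proof}
For each bracket $Y$ of length $\ell$ there is a product $g$ of
$3\cdot2^{\ell-1}-2$ flows with
\begin{equation}\label{e:commutator}
g=1+t^\ell Y+O(t^{\ell+1}).
\end{equation}
Indeed, for $\ell=1$ take $e^{tY}$. If $g$ satisfies \eqref{e:commutator} and
$u=e^{tX}$ is a flow, then
\[
ugu^{-1}g^{-1}=1+[u-1,g-1]\,u^{-1}g^{-1}=1+t^{\ell+1}[X,Y]+O(t^{\ell+2}),
\]
and this is a product of $2(3\cdot2^{\ell-1}-2)+2=3\cdot2^\ell-2$ flows.

Let $m=\ord f$ and let $f_m$ be the homogeneous part of $f$ of degree $m$. As
$Y$ runs through the brackets of length at most $\mu$, the vectors $(YZ)(0)$
span $\CN$. Choose a basis among them. In the corresponding linear coordinates,
any monomial of $f_m$ has degree at least $m/N$ in one of the variables. So
there is a bracket $Y$, of length $\ell\leq\mu$, such that for $v=(YZ)(0)$ the
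polynomial $f_m(Z+sv)$ has degree $b\geq m/N$ in $s$.

Take $g$ as in \eqref{e:commutator} for this $Y$. Then $gZ-Z-t^\ell v$ is
$t^\ell$ times a series in $(x,t)$ without constant term. Consequently, in the
auxiliary grading with $\deg x_i=1$ and $\deg t=1/\ell$, the lowest homogeneous
part of $gf=f(gZ)$ is exactly $f_m(Z+t^\ell v)$. In particular, some monomial
$Z^\beta t^{\ell b}$ with $|\beta|=m-b$ occurs in $gf$. Computing its weight, we
find
\[
\nu_g(f)\leq m-b+\frac{\ell b}{2\mu}\leq m-\frac b2\leq m-\frac m{2N}.\qedhere
\]
\end{proof}

\subsection{Iteration and end of the proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
(i) Suppose that $m:=\ord D$ satisfies $K_M<m<\infty$. We claim that
\begin{equation}\label{e:gap}
|\nu_g(I)-\nu_g(\bar I)|\leq\lambda\qquad\text{for every }g\in G.
\end{equation}
By Lemmas~\ref{l:reflection} and~\ref{l:order},
\[
\ord\Delta+\nu_g(I)\ \geq\ \nu_g(\Delta\, I)\ \geq\
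\min\{2\nu_g(I),\ \nu_g(\bar I)-k\}.
\]
Lemma~\ref{l:order} also gives
$\ord\Delta\leq\lambda<m/(2\mu)\leq\nu_g(I)\leq m$, so $2\nu_g(I)$ is strictly
greater than the left-hand side. Therefore
$\ord\Delta+\nu_g(I)\geq\nu_g(\bar I)-k$, that is,
$\nu_g(\bar I)-\nu_g(I)\leq\lambda$. Since $\ord\bar\Delta=\ord\Delta$ and
$\ord\bar D=m$, the second inclusion of Lemma~\ref{l:reflection} gives the same
inequality with $I$ and $\bar I$ exchanged. This proves \eqref{e:gap}.

For $g=1$, both $\nu_g(I)$ and $\nu_g(\bar I)$ equal $m$. A flow $e^{tX}$ fixes
$D$ if $X$ is of type $(0,1)$, and fixes $\bar D$ if $X$ is of type $(1,0)$.
Passing from $g$ to $g\,e^{tX}$ thus leaves one of the two numbers unchanged,
and so, by \eqref{e:gap}, lowers their minimum by at most $\lambda$. Hence
\[
\nu_g(I)\geq m-r\lambda\qquad\text{whenever $g$ is a product of $r$ flows.}
\]
Now apply Lemma~\ref{l:drop} to a component of $D$ of order $m$. For the
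resulting $g$,
\[
m-3\cdot2^{\mu-1}\lambda\leq\nu_g(I)\leq m-\frac m{2N}.
\]
Thus $m\leq3N2^\mu\lambda=K_M$, a contradiction.

(ii) For $s$ near $s_0$, the same splitting $Z=(z,w)$ serves for $M_s$, and
identifies its ring with $\C\dbl x\dbr$. Each coefficient of the solution
$\tau(x;s)$ of $\rho=0$ is a polynomial in finitely many coefficients of $\rho$
and in $1/\det\rho_\tau(0)$, and so is continuous in $s$. The same continuity
follows for the Taylor coefficients of the fields \eqref{e:basis} and of the
matrices $L^\alpha\rho_Z$. A nonzero coefficient of $\Delta$ therefore remains
nonzero near $s_0$, whence $\lambda_{M_s}\leq\lambda$. Next, extend each pure
field of $M$ to $M_s$ by keeping its components in the basis \eqref{e:basis}.
The value at $0$ of any bracket is then continuous in $s$. Finitely many
brackets that span at $s_0$ still span nearby, whence $\mu_{M_s}\leq\mu$.
\end{proof}

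\section{Application to smooth submanifolds and proofs of
Theorems~\ref{t:main1} and~\ref{t:main2}}\label{s:end}

It remains to see that finite mappings are CR-transversal. This was proved in
\cite{ER}, and the stronger statement below is due to Ebenfelt and Son
\cite{ES}. We include a proof so that nothing is left to a citation. The
divisibility step and the use of unique factorization are theirs; we finish with
brackets where they use Segre sets.

\begin{lem}\label{l:trans}
Let $M,M'\subset\CN$ be formal generic submanifolds of the same dimension, with
$M$ of finite type. A formal map $H$ that sends $M$ into $M'$ and satisfies
$J:=\det H_Z\neq0$ in $\C\dbl Z\dbr$ is CR-transversal.
\end{lem}

\begin{proof}
By \eqref{e:chain}, we have
$J\rho'_{Z'}(H,\bar H)=a\,\rho_Z\operatorname{adj}(H_Z)$. Some $d\times d$ minor
of $\rho'_{Z'}(H,\bar H)$ is a unit, so $\det a$ divides $J^d$ in $R$. In the
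same way it divides $\bar J^d$. In particular $\det a\neq0$. Suppose that it is
not a unit, and let $\pi$ be one of its prime factors in the unique
factorization domain $R$.

Write $J=\pi^ju$ with $j\geq1$ and $\pi\nmid u$. If $X$ is of type $(0,1)$, then
\[
0=XJ=\pi^{j-1}(ju\,X\pi+\pi\,Xu),
\]
so $\pi$ divides $X\pi$. Using $\bar J$, we get the same conclusion for $X$ of
type $(1,0)$. Hence all brackets preserve the ideal $(\pi)$. By finite type and
Nakayama's lemma, the brackets generate the $R$-module of all vector fields.
Thus $\pi$ divides every $\partial\pi/\partial x_i$. This is impossible, since
one of these derivatives has order $\ord\pi-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main2}]
The formal submanifolds $M_p$ associated with the points $p\in M$ form, locally,
a continuous family, and $\ell_p=K_{M_p}$. This number is finite by
\eqref{e:implications} and upper-semicontinuous by Theorem~\ref{t:main}(ii).
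Suppose that $j_p^{\ell_p}h_1=j_p^{\ell_p}h_2$. Then $h_1(p)=h_2(p)$, so the
Taylor series $H_1,H_2$ of \S\ref{ss:maps} send $M_p$ into the same formal
submanifold, and $\ord(H_2-H_1)>\ell_p$. The map $H_1$ is CR-transversal, by
assumption or by Lemma~\ref{l:trans}. Theorem~\ref{t:main}(i) gives $H_1=H_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main1}]
Essential finiteness implies holomorphic nondegeneracy by
\eqref{e:implications}, and a finite mapping has nonzero formal Jacobian
determinant by \S\ref{ss:basic}. So Theorem~\ref{t:main2} applies.
\end{proof}

\end{document}
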